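\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Link}{Link}
\DeclareMathOperator{\Star}{Star}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\red}{\mathrm{red}}
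\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Cvert}{\mathcal{C}_{\mathrm{Vertex}}}

\title{Graph products of II$_1$-factors beyond rigid graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much of a graph is remembered by a graph product of II$_1$-factors. To every graph we attach a reduced graph and a completion. Both are stable isomorphism invariants of the graph product in three settings: all finite graphs with non-amenable strong (AO) factors, all countable graphs with non-amenable stably solid factors, and finite prime graphs with arbitrary II$_1$-factors. Using the isomorphism of the free group factors, we show that nothing more can be recovered. This classifies graph products of free group factors over all countable graphs. We also classify graph products of the hyperfinite II$_1$-factor over all finite graphs.
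\end{abstract}

\maketitle

\section{Introduction}

Popa's deformation/rigidity theory has shown that many II$_1$-factors remember how they were assembled. Early examples are the unique prime factorization theorem of Ozawa and Popa \cite{OP04} and Ozawa's Kurosh type theorem for free products \cite{Oz06}. Tensor products and free products are the two extreme cases of the graph product $M_\Gamma=*_{v,\Gamma}(M_v,\tau_v)$. It was defined for groups by Green \cite{Gr} and for von Neumann algebras in \cite{Ml,CF}. Two vertex algebras commute if their vertices are adjacent, and are free otherwise.

This paper asks what $M_\Gamma$ remembers when the graph is arbitrary. We first state our main rigidity result, Theorem \ref{thmA}. We then show that it is optimal and derive classification results. Finally, we state the absorption theorem behind the optimality and describe the layout of the paper. All graphs are simple and countable, and all von Neumann algebras have separable predual.

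\subsection{Unique graph product decomposition}
For $S\subseteq\Gamma$ let $S^\perp=\Link(S)$ be the set of vertices adjacent to every vertex of $S$. For a vertex $v$ put
\[
\overline v=\Link(\Link(v))=\{x\in\Gamma:\Link(v)\subseteq\Link(x)\}.
\]
The vertices of $\overline v\setminus\{v\}$ are said to \emph{dominate} $v$. A graph is \emph{rigid} if no vertex is dominated. Let $\Cvert$ be the class of non-amenable II$_1$-factors with strong property (AO). Our starting point is \cite[Theorem A]{BCC}.

\medskip
\noindent{\bf Theorem (Borst, Caspers and Chen).} {\it Suppose that $M_\Gamma=N_\Lambda$, where $\Gamma,\Lambda$ are rigid and all vertex factors lie in $\Cvert$. Then there is an isomorphism $\alpha:\Gamma\to\Lambda$ such that $M_v$ is stably isomorphic to $N_{\alpha(v)}$ and $M_{\Star(v)}$ is unitarily conjugate to $N_{\Star(\alpha(v))}$ for all $v$. Corresponding connected components give unitarily conjugate subalgebras.}
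\medskip

Drimbe and Vaes \cite[Theorem C]{DV} recovered rigid graphs and their vertex factors when the latter are non-amenable and stably solid. Horbez and Ioana \cite[Theorem C]{HI} allowed arbitrary II$_1$-factors, over finite graphs whose connected components are prime and transvection-free. Here a \emph{module} is a set $C$ of vertices such that each vertex outside $C$ is adjacent to all or to none of $C$. A graph is \emph{prime} if it has at least four vertices and no proper module with more than one vertex. It is \emph{transvection-free} if $\Link(v)\not\subseteq\Star(x)$ whenever $x\neq v$, which is stronger than rigidity. Earlier results for property (T) vertex groups are in \cite{CDD}. For graph products of groups the isomorphism problem is solved in \cite{EH}.

To remove the rigidity assumption we introduce the following notions. Two vertices with the same link are called \emph{twins}.

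\begin{definition}\label{def:main}
A set $T\subseteq\Gamma$ is \emph{splitting} if there are vertices $x,y$ in different connected components of $\Gamma\setminus T$ with $T\subsetneq\Link(x)$ and $T\subsetneq\Link(y)$. A vertex is \emph{redundant} if its link is splitting.
\begin{enumerate}
\item The \emph{reduced graph} $\Gamma_\red\subseteq\Gamma$ is obtained by deleting all redundant vertices and keeping one vertex from each remaining class of twins.
\item The \emph{completion} $\widehat\Gamma$ is the graph whose vertices are the splitting sets and the sets $\Link(v)$, $v\in\Gamma$. Two such sets $T_1,T_2$ are adjacent if $T_1^\perp\subseteq T_2$.
\end{enumerate}
\end{definition}

Links and the sets $\overline v$ are always taken in the original graph, also for $v\in\Gamma_\red$.

\begin{theoremx}[Theorem \ref{thm:main}]\label{thmA}
Let $M_\Gamma$ and $N_\Lambda$ be stably isomorphic graph products of II$_1$-factors. Assume one of the following.
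\begin{enumerate}[\rm(a)]
\item The graphs are finite, all vertex factors have strong property (AO), and in neither graph do two vertices with the same star both carry an amenable factor.
\item The graphs are finite and all their connected components are prime.
\item All vertex factors are non-amenable and stably solid.
\end{enumerate}
Then $\widehat\Gamma\simeq\widehat\Lambda$, and there is an isomorphism $\alpha:\Gamma_\red\to\Lambda_\red$ such that $M_{\overline v}$ is stably isomorphic to $N_{\overline{\alpha(v)}}$ for all $v\in\Gamma_\red$. If $M_\Gamma=N_\Lambda$, there are unitaries $u_v$ with
\[
u_vM_{\overline v\cup\Link(v)}u_v^*=N_{\overline{\alpha(v)}\cup\Link(\alpha(v))}.
\]
If moreover $v$ is not isolated, then $u_vM_{\Gamma_v}u_v^*=N_{\Lambda_{\alpha(v)}}$, where $\Gamma_v$ and $\Lambda_{\alpha(v)}$ are the connected components of $v$ and $\alpha(v)$.
\end{theoremx}

For a rigid graph we have $\Gamma_\red=\Gamma$ and $\overline v=\{v\}$. Hence (a) contains the theorem of \cite{BCC} for finite graphs, (b) contains \cite[Theorem C]{HI}, and (c) contains \cite[Theorem C]{DV} for countable graphs. In each case the assumption of rigidity or of absence of transvections has been dropped.

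Case (b) puts no condition on the factors. It is new already for rigid graphs, such as the pentagon with a triangle glued along an edge. It also distinguishes the pentagon from the pentagon with one leaf attached, whatever II$_1$-factors sit on the vertices. Some condition on modules is needed in (b), because a module can be collapsed to a single vertex.

Two questions are left open. We do not treat strong (AO) factors over infinite graphs, which \cite{BCC} does in the rigid case. We also do not determine the amplification constants, which \cite[Theorem D]{HI} does for graphs of girth at least $5$ without vertices of degree $0$ or $1$.

\subsection{Classification of graph products}
One might hope to recover the whole graph, at least when it is prime. This is false. Let $L_\Gamma$ be the graph product with $\calL(\FF_2)$ at every vertex. The next theorem shows that Theorem \ref{thmA} extracts everything about the graph that can be extracted.

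\begin{theoremx}[Section \ref{sub:free}]\label{thmB}
For non-empty countable graphs $\Gamma$ and $\Lambda$ the following are equivalent:
\begin{enumerate}
\item $\widehat\Gamma\simeq\widehat\Lambda$;
\item $L_\Gamma\simeq L_\Lambda$;
\item $M_\Gamma$ and $N_\Lambda$ are stably isomorphic for some choice of non-amenable stably solid vertex factors.
\end{enumerate}
For finite graphs, these are also equivalent to each of:
\begin{enumerate}\setcounter{enumi}{3}
\item $\Gamma_\red\simeq\Lambda_\red$;
\item $M_\Gamma$ and $N_\Lambda$ are stably isomorphic for some choice of vertex factors in $\Cvert$.
\end{enumerate}
For finite graphs with prime connected components, $\Cvert$ may be replaced in {\rm(5)} by the class of all II$_1$-factors.
\end{theoremx}

Next let $R_\Gamma$ be the graph product with the hyperfinite II$_1$-factor $R$ at every vertex. Invariants of $R_\Gamma$ were found in \cite[Theorem F]{BCC}, \cite{CC} and \cite{HI}, and \cite{HI} gives a classification for transvection-free graphs. Given a finite graph, label each vertex by $R$ and apply the following moves for as long as possible.
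\begin{enumerate}[(M1)]
\item If two vertices labelled $R$ have the same star, delete one of them.
\item If two vertices are twins, delete one and label the other by $\calL(\FF_2)$.
\item Delete a redundant vertex.
\item Change the label of a dominated vertex from $R$ to $\calL(\FF_2)$.
\end{enumerate}

\begin{theoremx}[Section \ref{sub:hyp}]\label{thmC}
Up to isomorphism, the resulting labelled graph $\Gamma^R$ does not depend on the choice of moves. For non-empty finite graphs, $R_\Gamma$ and $R_\Lambda$ are isomorphic if and only if they are stably isomorphic, if and only if $\Gamma^R\simeq\Lambda^R$ as labelled graphs.
\end{theoremx}

\subsection{Other results}
The isomorphisms in Theorems \ref{thmB} and \ref{thmC} come from the following absorption theorem. Its proof uses the isomorphism of the free group factors, established by OpenAI \cite{OAI} and reproved by Shlyakhtenko \cite{Sh}. Theorem \ref{thmA} is independent of these two preprints.

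\begin{theoremx}[Section \ref{sec:abs}]\label{thmD}
Let $M_\Gamma$ be a graph product of tracial von Neumann algebras. Let $v$ be dominated by vertices $x,y$ in different connected components of $\Gamma\setminus\Star(v)$. Suppose that $M_x$ and $M_y$ are diffuse and that $M_v$ is $\calL(\ZZ)$, $R$ or a free group factor. Then there is a trace-preserving isomorphism $M_{\Gamma\setminus\{v\}}\to M_\Gamma$ that is the identity on $M_{\Link(v)}$.
\end{theoremx}

It follows that rigid graphs are exactly the graphs over which the vertex factors in $\Cvert$ can always be recovered (Corollary \ref{cor:dominated}). It also follows that two non-isomorphic prime graphs can have W$^*$-equivalent right-angled Artin groups (Corollary \ref{cor:raag}). This rules out the extension of the classification of these groups that is left open in \cite[Section 1.3]{HI}.

\subsection{Paper overview}
Section \ref{sec:prelim} lists the results that we quote, and Section \ref{sec:graphs} treats the combinatorics of splitting sets. Section \ref{sec:tech} adapts the embedding techniques of \cite[Section 5]{BCC}. In Section \ref{sec:rigidity} we prove Theorem \ref{thmA}. As in \cite{BCC}, we pass between the two decompositions by taking relative commutants. The new steps are Lemma \ref{lem:module}, which shows that any failure to match links produces a module, and Proposition \ref{prop:links}, which detects non-redundant vertices. Section \ref{sec:abs} proves Theorem \ref{thmD}, and Section \ref{sec:class} proves Theorems \ref{thmB} and \ref{thmC}.

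\section{Preliminaries}\label{sec:prelim}

\subsection{Intertwining and relative amenability}
Let $\calM$ be a II$_1$-factor. Subalgebras $P\subseteq 1_P\calM1_P$ need not be unital, and we write $P^c=P'\cap1_P\calM1_P$.

Following Popa \cite{Po}, we write $P\prec Q$ if there are projections $r\in P$ and $p\in Q$, a normal unital $*$-homomorphism $\theta:rPr\to pQp$ and a non-zero partial isometry $V\in p\calM r$ with $\theta(x)V=Vx$ for $x\in rPr$. Equivalently, no net of unitaries $u_i\in P$ satisfies $\|\EE_Q(a^*u_ib)\|_2\to0$ for all $a,b\in\calM$.

For unital $Q$ we write $P\lessdot Q$ if $P$ is amenable relative to $Q$ \cite{OP10}. This means that $1_P\langle\calM,e_Q\rangle1_P$ has a $P$-central positive functional restricting to $\tau$ on $1_P\calM1_P$. A non-unital $Q$ is first replaced by $Q\oplus\CC(1-1_Q)$.

Both relations pass to unital subalgebras of $P$. They do not change when $\calM$ is amplified or when $Q$ is replaced by a matrix amplification. We also use the following standard facts.
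\begin{enumerate}[({I}1)]
\item If $P\prec Q$, then $Q^c\prec P^c$ \cite[Lemma 3.5]{Va08}.
\item If $P_1\prec P_2\prec P_3$ and $P_2^c$ is a factor, then $P_1\prec P_3$ \cite[Lemma 2.4]{DHI}.
\item If $P\prec Q$ and $P^c$ is a factor, then $P\lessdot Q$ \cite[Lemmas 2.4 and 2.6]{DHI}. The relation $\lessdot$ is transitive \cite[Proposition 2.4]{OP10}.
\item If $P\not\prec Q_j$ for all $j$, one net of unitaries witnesses this for all $j$ \cite[Lemma 5.5]{BCC}.
\item If $P\not\prec Q$, then $A\not\prec Q$ for some unital abelian $A\subseteq P$ \cite[Corollary F.14]{BO}.
\end{enumerate}

\begin{theorem}[{\cite[Theorem A]{Va14}}]\label{thm:vaes}
Let $\calM=P_1*_DP_2$ be a tracial amalgamated free product, let $A\subseteq e\calM e$ be amenable, and put $B=\Nor_{e\calM e}(A)''$. Then $A\prec D$, or $B\prec P_i$ for some $i$, or $B\lessdot D$.
\end{theorem}

The next lemma is well known.

\begin{lemma}\label{lem:unitary}
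Let $B\subseteq e\calM e$ and $C\subseteq\calM$ be II$_1$-subfactors with $1_B=e$ and $1_C=1$. Let $V$ be a non-zero partial isometry with $V^*V\in B$ and $VBV^*\subseteq C$. Then $uBu^*\subseteq C$ for some unitary $u\in\calM$. If $e=1$ and $VBV^*$ is a corner of $C$, we may take $uBu^*=C$.
\end{lemma}
\begin{proof}
Cutting $V$ by a projection of $B$, assume $\tau(V^*V)=\tau(e)/k$ with $k$ an integer. Choose partial isometries $b_1,\dots,b_k\in B$ with $b_i^*b_i=V^*V$ and $\sum b_ib_i^*=e$. Choose $c_1,\dots,c_k\in C$ with $c_i^*c_i=VV^*$ and orthogonal ranges. Any unitary $u$ with $ue=\sum c_iVb_i^*$ works.
\end{proof}

\subsection{Graph products}
We identify sets of vertices with induced subgraphs. A non-empty graph is \emph{irreducible} if it has no partition into non-empty sets $S,T$ with $T\subseteq S^\perp$. Prime graphs and disconnected graphs are irreducible.

Let $N_\Lambda$ be a graph product of tracial von Neumann algebras, and write $\EE_X$ for the expectation onto $N_X$, where $N_\varnothing=\CC$. A \emph{reduced operator} of type $\uu$ is a product of trace zero elements of vertex algebras along a reduced word $\uu$ of the right-angled Coxeter group of $\Lambda$. These operators, together with $1$, span a dense $*$-subalgebra. We use the following basic facts; see \cite{CF} and \cite[Sections 2 and 3]{BCC}.
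\begin{itemize}
\item If $\Lambda=X\cup Z$ and no edge joins $X\setminus Z$ to $Z\setminus X$, then $N_\Lambda=N_X*_{N_{X\cap Z}}N_Z$.
\item If $\Lambda$ is partitioned into modules $C$, then $N_\Lambda$ is the graph product of the algebras $N_C$ over the quotient graph.
\item If all vertex algebras are II$_1$-factors, then $N_X$ is a II$_1$-factor for $X\neq\varnothing$, and $N_X'\cap N_\Lambda=N_{X^\perp}$. In this case $N_X$ is amenable only if $X$ is a clique of amenable factors.
\end{itemize}

Fix $X,Z\subseteq\Lambda$. Every word has a reduced decomposition $\uu=\uu_l\uu_c\uu_r$ in which $\uu_l$ has its letters in $X$, $\uu_r$ has its letters in $Z$, and $\uu_c$ can neither start with a letter of $X$ nor end with a letter of $Z$. Decompose reduced operators $a=a_la_ca_r$ and $b=b_lb_cb_r$ accordingly, with $a$ of type $\uu$. By \cite[Proposition 5.1]{BCC}, which rests on \cite{CdS},
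\begin{equation}\label{eq:formula}
\EE_Z(a^*xb)=\tau(a_c^*b_c)\,a_r^*\,\EE_{X\cap Z\cap\Link(\uu_c)}(a_l^*xb_l)\,b_r,\qquad x\in N_X.
\end{equation}
Here $\Link(\uu_c)$ is the link of the set of letters of $\uu_c$.

\begin{theorem}[{\cite[Theorem 5.3]{BCC}}]\label{thm:square}
If $P\subseteq pN_\Lambda p$ satisfies $P\lessdot N_X$ and $P\lessdot N_Z$, then $P\lessdot N_{X\cap Z}$.
\end{theorem}

\subsection{Vertex factors}
A tracial von Neumann algebra $M$ has \emph{strong property (AO)} \cite{HoIs} if there are a $\sigma$-weakly dense unital C$^*$-algebra $A\subseteq M$ and a nuclear C$^*$-algebra $C\supseteq A$ on $L^2(M)$ such that $[C,JAJ]$ consists of compact operators. We use this only through the following result.

\begin{theorem}[{\cite[Theorem I]{BCC}}]\label{thm:AO}
Let $N_X$ be a graph product of II$_1$-factors with strong property (AO), and let $P\subseteq N_X$ be unital and diffuse. Then $P'\cap N_X$ is amenable, or $P\prec N_{X'}$ for some $X'\subsetneq X$.
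\end{theorem}

We call $M$ \emph{stably solid} \cite[Definition 3.1]{DV} if, for every tracial $D$ and every $P\subseteq p(D\ovt M)p$ with $P\not\prec D$, the algebra $P'\cap p(D\ovt M)p$ is amenable relative to $D$. Factors of icc hyperbolic groups have both properties \cite{HoIs,DV}, and $R$ has strong property (AO).

\section{Closed sets and splitting sets}\label{sec:graphs}

Call $S\subseteq\Gamma$ \emph{closed} if $S=S^{\perp\perp}$, or equivalently if $S=T^\perp$ for some $T$. Let $\Cl(\Gamma)$ be the set of closed sets. It contains $\varnothing$ and $\Gamma$. The smallest closed set containing $v$ is $\overline v$, so $v$ and $v'$ are adjacent exactly when $\overline v\subseteq\Link(v')$. Therefore $v\mapsto\Link(v)$ identifies $\Gamma$ modulo twins with an induced subgraph $\Gamma^0$ of $\widehat\Gamma$.

If $x,y$ witness that $T$ is splitting, then $T=\Link(x)\cap\Link(y)$. Thus splitting sets are closed and $\widehat\Gamma$ is countable. In the language of \cite{HHM}, the vertices $x,y$ form a two-pair.

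An \emph{orthoisomorphism} is an isomorphism of ordered sets $\phi:\Cl(\Gamma)\to\Cl(\Lambda)$ with $\phi(S^\perp)=\phi(S)^\perp$ for all $S$.

\begin{lemma}\label{lem:splitting}
An orthoisomorphism $\phi$ maps splitting sets to splitting sets.
\end{lemma}
\begin{proof}
Let $x,y$ witness that $T$ is splitting. Choose $x'\in\phi(\overline x)$ and $y'\in\phi(\overline y)$. Then $\Link(x')\supseteq\phi(\Link(x))\supsetneq\phi(T)$, and likewise for $y'$.

Suppose that $x'=w_0,w_1,\dots,w_k=y'$ is a path in $\Lambda\setminus\phi(T)$. Since $\overline{w_i}\not\subseteq\phi(T)$, we can choose $b_i\in\phi^{-1}(\overline{w_i})\setminus T$. From $\overline{w_{i+1}}\subseteq\overline{w_i}^{\,\perp}$ we see that $b_i$ and $b_{i+1}$ are adjacent. Now $b_0\in\overline x$, and $x$ has a neighbour outside $T$, which is then also a neighbour of $b_0$. So $b_0$ and $x$ lie in the same component of $\Gamma\setminus T$. The same holds for $b_k$ and $y$. This connects $x$ to $y$ in $\Gamma\setminus T$, a contradiction.
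\end{proof}

\begin{lemma}\label{lem:completion}
Every $T\in\widehat\Gamma\setminus\Gamma^0$ is dominated in $\widehat\Gamma$ by two vertices of $\Gamma^0$ that lie in different components of $\widehat\Gamma\setminus\Star_{\widehat\Gamma}(T)$.
\end{lemma}
\begin{proof}
Let $x,y$ witness that $T$ is splitting. If $T_1^\perp\subseteq T$, then $T_1^\perp$ lies in $\Link(x)$ and in $\Link(y)$. So these two vertices of $\Gamma^0$ dominate $T$.

Suppose that $\Link(x)=T_0,\dots,T_k=\Link(y)$ is a path avoiding $\Star_{\widehat\Gamma}(T)$. Then $T_i^\perp\not\subseteq T$, so we can choose $b_i\in T_i^\perp\setminus T$ with $b_0=x$ and $b_k=y$. Since $b_i\in T_{i+1}$ and $b_{i+1}\in T_{i+1}^\perp$, this is a path from $x$ to $y$ in $\Gamma\setminus T$, a contradiction.
\end{proof}

\section{Embeddings and relative amenability in graph products}\label{sec:tech}

In this section and the next, $M=M_\Gamma$ and $N=N_\Lambda$ are stably isomorphic graph products of II$_1$-factors. We realize both as corners of one II$_1$-factor $\calM$. Then $M_S^c=M_{S^\perp}$ and $N_X^c=N_{X^\perp}$ are factors. By (I2) and (I3), among the algebras $M_S$ and $N_X$ the relation $\prec$ is transitive and implies $\lessdot$. We use this without further comment. By (I1),
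\begin{equation}\label{eq:duality}
M_S\prec N_{Y^\perp}\iff N_Y\prec M_{S^\perp},\qquad S\subseteq\Gamma,\ Y\subseteq\Lambda.
\end{equation}

The setting is symmetric, so every result has a mirror version with $M$ and $N$ exchanged. For the proofs we take $\calM=\Mat_n(\CC)\otimes N$ and identify $N$ with $e_{11}\otimes N$. If $M=N$ we take $n=1$. Put $\calN_X=\Mat_n(\CC)\otimes N_X$. Formula \eqref{eq:formula} and Theorem \ref{thm:square} apply to the algebras $\calN_X$: add to $\Lambda$ a vertex that carries $\Mat_n(\CC)$ and is adjacent to all others.

\subsection{Embeddings and relative commutants}
The next two results are variants of \cite[Proposition 5.8 and Theorem 5.11]{BCC}; see also \cite{HI}. We prove them in the form that we need.

\begin{lemma}\label{lem:mixing}
Let $P\subseteq p\calN_Xp$ be a von Neumann subalgebra.
\begin{enumerate}
\item If $P\prec N_Z$, then $P\prec\calN_{X\cap Z}$ inside $\calN_X$.
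\item If $P\not\prec N_{X\cap\Link(z)}$ for all $z\in\Lambda\setminus X$, then $P^c\subseteq\calN_X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise there are unitaries $u_i\in P$ with $\|\EE_{X\cap Z}(a^*u_ib)\|_2\to0$ for all $a,b\in\calN_X$. By \eqref{eq:formula}, $\|\EE_Z(a^*u_ib)\|_2\to0$ for all reduced operators $a,b$. By density this holds for all $a,b\in\calM$, so $P\not\prec N_Z$.

(2) Take a net $(u_i)$ as in (I4) and apply \eqref{eq:formula} with $Z=X$. If the reduced operator $a$ is not in $\calN_X$, then $\uu_c$ contains a letter $z\notin X$, and $\Link(\uu_c)\subseteq\Link(z)$. Hence $\|\EE_X(a^*u_ib)\|_2\to0$ for all $a\in\calM\ominus\calN_X$ and $b\in\calM$. For $y\in P^c$, the element $a=y-\EE_X(y)$ lies in $P^c$. So $\|\EE_X(a^*a)\|_2=\|\EE_X(a^*u_ia)\|_2\to0$, and $a=0$.
\end{proof}

By (1), $N_X\prec N_Z$ holds only if $X\subseteq Z$. By Theorem \ref{thm:square}, if $N_X\lessdot N_Z$ and $X\cap Z=\varnothing$, then $N_X$ is amenable.

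\begin{proposition}\label{prop:embed}
Let $S\subseteq\Gamma$ be non-empty and suppose that $M_S\prec N_X$.
\begin{enumerate}
\item If $M_S\prec N_Z$, then $M_S\prec N_{X\cap Z}$.
\item If $M_S\not\prec N_{X\cap\Link(z)}$ for all $z\notin X$, then $uM_{S\cup S^\perp}u^*\subseteq\calN_X$ for some unitary $u\in\calM$.
\item Suppose that $X$ is the smallest set with $M_S\prec N_X$. Then $M_{S\cup S^\perp}\prec N_{X\cup X^\perp}$. If all $N_w$ have strong property (AO), then also $M_{S^\perp}\lessdot N_{X^\perp}$.
\item Suppose that $S$ and $X$ are closed and that $N_X\prec M_S$. Then $M_S$ and $N_X$ are stably isomorphic. If $M=N$, then $uM_{S\cup S^\perp}u^*=N_{X\cup X^\perp}$ for some unitary $u$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\theta:rM_Sr\to pN_Xp$ and $V$ witness $M_S\prec N_X$. Put $P=\theta(rM_Sr)$. The support of $\EE_X(VV^*)$ commutes with $P$, so after cutting $\theta$ we may assume that this support is $p$. We have $VV^*\in P^c$ and $V^*V=rq$ for a projection $q\in M_{S^\perp}$. Moreover,
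\begin{equation}\label{eq:corners}
V(rM_Srq)V^*=PVV^*,\qquad V(rqM_{S^\perp}q)V^*=VV^*P^cVV^*.
\end{equation}
In particular $P\prec M_S\prec P$, and so $P^c\prec M_{S^\perp}\prec P^c$. We claim that for every $Z$,
\begin{equation}\label{eq:transfer}
P\prec N_Z\quad\Longrightarrow\quad M_S\prec N_{X\cap Z}.
\end{equation}
Indeed, Lemma \ref{lem:mixing}(1) gives a non-zero partial isometry $V_1\in N_Xp$ intertwining a corner of $P$ into $N_{X\cap Z}$. We have $V_1V\neq0$, because $\EE_X(V_1VV^*V_1^*)=V_1\EE_X(VV^*)V_1^*\neq0$. The polar part of $V_1V$ intertwines a corner of $M_S$ into $N_{X\cap Z}$.

(1) We have $P\prec M_S\prec N_Z$, so \eqref{eq:transfer} applies.

(2) By \eqref{eq:transfer} and Lemma \ref{lem:mixing}(2), $P^c\subseteq\calN_X$. Hence $VM_{S\cup S^\perp}V^*\subseteq\calN_X$, and Lemma \ref{lem:unitary} applies.

(3) By \eqref{eq:transfer}, $P\not\prec N_Z$ unless $X\subseteq Z$. If $z\notin X\cup X^\perp$, then $X\not\subseteq\Link(z)$. So Lemma \ref{lem:mixing}(2), applied to $X\cup X^\perp$, gives $P^c\subseteq N_X\ovt N_{X^\perp}$. Therefore
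\begin{equation}\label{eq:commutant}
P^c=Q\ovt N_{X^\perp},\qquad\text{where }Q=P'\cap pN_Xp.
\end{equation}
With \eqref{eq:corners} this proves the first claim.

For the second, take a projection $p_1\in P$ of trace $1/k$ in $N_X$, and write $N_X=\Mat_k(\CC)\otimes p_1N_Xp_1$. The unital subfactor $\Mat_k(\CC)\otimes p_1Pp_1$ of $N_X$ embeds in no $N_{X'}$ with $X'\subsetneq X$, and its relative commutant is isomorphic to $Q$. By Theorem \ref{thm:AO}, $Q$ is amenable. Hence $M_{S^\perp}\lessdot P^c\lessdot N_{X^\perp}$.

(4) Since $N_X\prec M_S$, the set $X$ is the smallest one with $M_S\prec N_X$. So \eqref{eq:commutant} holds. By (I1), $P^c\prec M_{S^\perp}\prec N_{X^\perp}$, and thus $Q\prec N_{X^\perp}$. Lemma \ref{lem:mixing}(1) gives $Q\prec\CC$, so $Q$ has a minimal projection $p_1$. Our normalization gives $p_1V\neq0$.

Replace $\theta$ by $\theta(\cdot)p_1$ and $V$ by the polar part of $p_1V$. Then $P^c=pN_{X^\perp}$, and $VV^*=pq'$ for a projection $q'\in N_{X^\perp}$. Take relative commutants in the second identity of \eqref{eq:corners}. As $S$ and $X$ are closed, we obtain $V(rM_Srq)V^*=pN_Xpq'$. Hence $rM_Sr\simeq pN_Xp$. Also $VM_{S\cup S^\perp}V^*$ is a corner of $N_{X\cup X^\perp}$, so Lemma \ref{lem:unitary} gives the last claim.
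\end{proof}

\subsection{Relative amenability}

\begin{lemma}\label{lem:solid}
Let $S\subseteq\Gamma$ and $w\in\Lambda$ satisfy $M_S\not\prec N_{\Link(w)}$. If $M_S\not\prec N_{\Star(w)}$, or if $N_w$ is stably solid, then $M_{S^\perp}\lessdot N_{\Lambda\setminus\{w\}}$.
\end{lemma}
\begin{proof}
Suppose first that $M_S\not\prec N_{\Star(w)}$. By (I5) there is an abelian $A\subseteq M_S$ with $A\not\prec N_{\Star(w)}$. Apply Theorem \ref{thm:vaes} to
\[
\calM=\calN_{\Star(w)}*_{\calN_{\Link(w)}}\calN_{\Lambda\setminus\{w\}}.
\]
The algebra $B=\Nor_M(A)''$ contains $A$ and $M_{S^\perp}$. So the only possibilities are $B\prec N_{\Lambda\setminus\{w\}}$ and $B\lessdot N_{\Link(w)}$. Both give the conclusion.

Now suppose that $M_S\prec N_{\Star(w)}$ and that $N_w$ is stably solid. For $z\notin\Star(w)$ we have $\Star(w)\cap\Link(z)\subseteq\Link(w)$. By Proposition \ref{prop:embed}(2) we may assume that $M_{S\cup S^\perp}\subseteq\calN_{\Link(w)}\ovt N_w$. Stable solidity gives $M_{S^\perp}\lessdot N_{\Link(w)}$.
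\end{proof}

For infinite graphs we need Theorem \ref{thm:square} for infinite intersections.

\begin{lemma}\label{lem:infinite}
Let $P\subseteq p\calM p$ and $X\subseteq\Lambda$. If $P\lessdot N_{\Lambda\setminus\{w\}}$ for all $w\notin X$, then $P\lessdot N_X$.
\end{lemma}
\begin{proof}
Let $F\subseteq\Lambda\setminus X$ be finite, and put $G=X\cup F$ and $Z=\Lambda\setminus F$. By Theorem \ref{thm:square} there is a $P$-central positive functional $\Omega_F$ on $\langle\calM,e_{\calN_Z}\rangle$ with $\Omega_F(x)=\tau(px)$ for $x\in\calM$.

Apply \eqref{eq:formula} to the pair $G,Z$, with the middle parts $a_c$ running through an orthonormal basis of reduced operators. This shows that the $\calN_G$-$\calN_Z$-bimodule $L^2(\calM)$ is a direct sum of bimodules $L^2(\calN_G)\otimes_{\calN_U}L^2(\calN_Z)$ with $U\subseteq G\cap Z=X$. Acting on the first legs gives a unital $*$-homomorphism
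\[
\pi:\langle\calN_G,e_{\calN_X}\rangle\to\langle\calM,e_{\calN_Z}\rangle
\]
that is the identity on $\calN_G$. For $T\in\langle\calM,e_{\calN_X}\rangle$ put $\Phi_F(T)=\pi(e_{\calN_G}Te_{\calN_G})$. This map is unital, completely positive and $\calN_G$-bimodular, and it equals $\EE_G$ on $\calM$.

Let $\Psi_F=\Omega_F\circ\Phi_F$. Both $\Psi_F$ and $\Omega_F$ are dominated by $\tau$ on $\calM$. For $a\in P$, replace $a$ by $\EE_G(a)$, use bimodularity, and replace it back. The Cauchy--Schwarz inequality gives
\[
|\Psi_F(aT-Ta)|\leq4\,\|a-\EE_G(a)\|_2\,\|T\|.
\]
As $F$ increases to $\Lambda\setminus X$, we have $\EE_G\to\mathrm{id}$ pointwise in $\|\cdot\|_2$. So any weak$^*$ cluster point of $(\Psi_F)$ is $P$-central and equals $\tau(p\,\cdot)$ on $\calM$.
\end{proof}

\section{Graph product rigidity}\label{sec:rigidity}

For $S\in\Cl(\Gamma)$ and $Y\in\Cl(\Lambda)$ define
\[
\phi(S)=\{w\in\Lambda:N_w\prec M_S\},\qquad\psi(Y)=\{v\in\Gamma:M_v\prec N_Y\}.
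\]
Both maps preserve inclusions. The key result of this section is the following.

\begin{theorem}\label{thm:lattice}
Under each of the assumptions {\rm(a), (b), (c)} of Theorem \ref{thmA}, the map $\phi$ is an orthoisomorphism $\Cl(\Gamma)\to\Cl(\Lambda)$ with inverse $\psi$. In cases {\rm(a)} and {\rm(b)}, moreover, $M_S\prec N_{\phi(S)}\prec M_S$ for all closed $S$.
\end{theorem}

\subsection{Finite graphs}
Let $\Gamma$ and $\Lambda$ be finite. By Proposition \ref{prop:embed}(1), for non-empty $S$ there is a smallest set $\supp(M_S)\subseteq\Lambda$ with $M_S\prec N_{\supp(M_S)}$. It is non-empty because $M_S$ is diffuse. Define $\supp(N_Y)\subseteq\Gamma$ in the same way, and abbreviate $X_v=\supp(M_v)$.

We record three facts. First, by Proposition \ref{prop:embed}(3),
\begin{equation}\label{eq:adjacent}
X_{v'}\subseteq X_v\cup X_v^\perp\quad\text{whenever $v$ and $v'$ are adjacent.}
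\end{equation}
Second,
\begin{equation}\label{eq:vertexwise}
M_S\prec N_{Y^\perp}\quad\text{whenever }X_v\subseteq Y^\perp\text{ for all }v\in S.
\end{equation}
Indeed, \eqref{eq:duality} gives $N_Y\prec M_{\Link(v)}$ for all $v\in S$. Hence $N_Y\prec M_{S^\perp}$ by Proposition \ref{prop:embed}(1), and we apply \eqref{eq:duality} again.

Third, with $X=\supp(M_S)$,
\begin{equation}\label{eq:irreducible}
M_{S^\perp}\lessdot N_{X^\perp}\quad\text{whenever $X$ is irreducible and $|X|\geq2$.}
\end{equation}
Indeed, for $w\in X$ we have $X\not\subseteq\Star(w)$, so $M_{S^\perp}\lessdot N_{\Lambda\setminus\{w\}}$ by Lemma \ref{lem:solid}. Also $M_{S^\perp}\lessdot N_{X\cup X^\perp}$. Now apply Theorem \ref{thm:square}.

The next lemma needs no assumption on the finite graphs or on the factors.

\begin{lemma}\label{lem:module}
Suppose that $v,v'\in\Gamma$ are adjacent and $X_v\cap X_{v'}\neq\varnothing$. Then there are an irreducible set $Y\subseteq\Lambda$ and a connected module $C\subseteq\Gamma$ containing $v$ and $v'$ such that
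\[
C\subseteq\supp(N_Y)\qquad\text{and}\qquad Y\subseteq X_a\subseteq Y\cup Y^\perp\ \text{ for all }a\in C.
\]
\end{lemma}
\begin{proof}
Let $Y$ be an irreducible component of $X_v$ that meets $X_{v'}$. Thus $Y$ is irreducible and $Y\subseteq X_v\subseteq Y\cup Y^\perp$. Let $C$ be the connected component of $v$ in the subgraph $\{a\in\Gamma:Y\subseteq X_a\subseteq Y\cup Y^\perp\}$.

We claim that if $b$ is adjacent to some $a\in C$, then $b\in C$ or $X_b\subseteq Y^\perp$. By \eqref{eq:adjacent}, $X_b\subseteq X_a\cup X_a^\perp\subseteq Y\cup Y^\perp$. Suppose that $Y_1=X_b\cap Y$ is non-empty. By \eqref{eq:adjacent} again, $Y\subseteq X_a\subseteq X_b\cup X_b^\perp$, so $Y\setminus Y_1\subseteq Y_1^\perp$. Irreducibility gives $Y_1=Y$, and thus $b\in C$. This proves the claim. In particular $v'\in C$.

Put $U=\supp(N_Y)$ and let $a\in C$. By Proposition \ref{prop:embed}(3),
\[
M_a\prec N_{Y\cup Y^\perp}\prec M_{U\cup U^\perp},
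\]
so $a\in U\cup U^\perp$. If $a\in U^\perp$, then $N_Y\prec M_{\Link(a)}$, and \eqref{eq:duality} gives $X_a\subseteq Y^\perp$. This contradicts $Y\subseteq X_a$. Hence $C\subseteq U$.

Finally, let $b\notin C$ be adjacent to a vertex of $C$. By the claim, $M_b\prec N_{Y^\perp}$. So $N_Y\prec M_{\Link(b)}$, and $C\subseteq U\subseteq\Link(b)$. Thus $C$ is a module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice} in cases {\rm(a)} and {\rm(b)}]
We first show that $X_v\cap X_{v'}=\varnothing$ for adjacent $v,v'$. Suppose not. Take $Y$ and $C$ from Lemma \ref{lem:module}, and put $U=\supp(N_Y)$. We claim that
\begin{equation}\label{eq:amenable}
M_{\Link(a)\cap C}\ \text{ is amenable for every }a\in C.
\end{equation}

\emph{Case (a).} We have $X_a^\perp\subseteq Y^\perp$. Proposition \ref{prop:embed}(3) and its mirror version give
\[
M_{\Link(a)}\lessdot N_{Y^\perp}\lessdot M_{U^\perp}.
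\]
Since $C\subseteq U$, the sets $C$ and $U^\perp$ are disjoint. This proves \eqref{eq:amenable}.

\emph{Case (b).} As $C$ is a connected module with at least two vertices, it is a connected component of $\Gamma$. So $U\supseteq C$ is prime or disconnected. Hence $U$ is irreducible, $|U|\geq2$ and $U^\perp=\varnothing$.

If $Y^\perp=\varnothing$, then $X_a=Y$. Also $|Y|\geq2$, since $\Lambda$ has no isolated vertex. So \eqref{eq:amenable} follows from \eqref{eq:irreducible}.

If $Y^\perp\neq\varnothing$, put $U_1=\supp(N_{Y^\perp})$. Proposition \ref{prop:embed}(3), applied to $N_Y$ and to $N_{Y^\perp}$, gives $U_1\subseteq U\subseteq U_1\cup U_1^\perp$. Hence $U_1=U$. Applying \eqref{eq:irreducible} to $N_Y$ and to $N_{Y^\perp}$, we find that $N_{Y^\perp}$ and $N_Y$ are both amenable. Since $X_a\cup X_a^\perp\subseteq Y\cup Y^\perp$, we have $M_{\Link(a)}\prec N_Y\ovt N_{Y^\perp}$. This proves \eqref{eq:amenable}.

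By \eqref{eq:amenable}, each $\Link(a)\cap C$ is a clique of amenable factors. As $C$ is connected and $|C|\geq2$, the set $C$ is itself a clique of amenable factors. Because it is a module, its vertices have the same star. This is excluded both in (a) and in (b).

By \eqref{eq:adjacent} we conclude that $X_{v'}\subseteq X_v^\perp$ for all adjacent $v,v'$. Now let $S$ be closed, and consider the closed set
\[
Y=\Big(\bigcup_{v\in S^\perp}X_v\Big)^\perp.
\]
Then $X_{v'}\subseteq Y$ for $v'\in S$, and $X_v\subseteq Y^\perp$ for $v\in S^\perp$. By \eqref{eq:vertexwise}, $M_S\prec N_Y$ and $M_{S^\perp}\prec N_{Y^\perp}$. By (I1) we get $M_S\prec N_Y\prec M_S$, and therefore $\phi(S)=Y$. The same holds for $\psi$ by symmetry, so $\phi$ and $\psi$ are inverse to each other. Taking relative commutants gives $\phi(S^\perp)=\phi(S)^\perp$.
\end{proof}

\subsection{Countable graphs}
Supports need not exist for infinite graphs, so we use relative amenability instead.

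\begin{proof}[Proof of Theorem \ref{thm:lattice} in case {\rm(c)}]
Let $S$ be closed and $w\notin\phi(S)$. By \eqref{eq:duality}, $M_{S^\perp}\not\prec N_{\Link(w)}$. Lemma \ref{lem:solid}, applied to $S^\perp$, gives $M_S\lessdot N_{\Lambda\setminus\{w\}}$. By Lemma \ref{lem:infinite},
\begin{equation}\label{eq:relam}
M_S\lessdot N_{\phi(S)}.
\end{equation}
If $N_w\lessdot M_S$, then $N_w\lessdot N_{\phi(S)}$, and non-amenability of $N_w$ forces $w\in\phi(S)$. With the mirror statement, we obtain for closed $S$ and $Y$ that
\begin{equation}\label{eq:upgrade}
N_w\lessdot M_S\iff w\in\phi(S),\qquad M_v\lessdot N_Y\iff v\in\psi(Y).
\end{equation}

We show that $\phi(S^\perp)=\phi(S)^\perp$. If $w\in\phi(S^\perp)$, then $M_S\prec N_{\Link(w)}$ by \eqref{eq:duality}, and so $\phi(S)\subseteq\Link(w)$. Conversely, let $\phi(S)\subseteq\Link(w)$. For $v\in S$, \eqref{eq:relam} and \eqref{eq:upgrade} give $M_v\prec N_{\Link(w)}$, and hence $N_w\prec M_{\Link(v)}$. The mirror version of Lemma \ref{lem:infinite} gives $N_w\lessdot M_{S^\perp}$, that is, $w\in\phi(S^\perp)$.

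In particular $\phi(S)=\phi(S^\perp)^\perp$ is closed. The same statements hold for $\psi$. By \eqref{eq:relam} and \eqref{eq:upgrade}, $S\subseteq\psi(\phi(S))$. Applied to $S^\perp$, this gives $S^\perp\subseteq\psi(\phi(S))^\perp$, so $\psi(\phi(S))\subseteq S$. Thus $\psi\circ\phi=\mathrm{id}$, and by symmetry $\phi\circ\psi=\mathrm{id}$.
\end{proof}

\subsection{Unique graph product decomposition}
Closed sets alone do not distinguish the pentagon from the pentagon with a leaf. The next proposition supplies the missing information.

\begin{proposition}\label{prop:links}
Suppose that $\phi$ is an orthoisomorphism with inverse $\psi$. If $w\in\Lambda$ is not redundant, then $\psi(\Link(w))=\Link(v)$ for some non-redundant $v\in\Gamma$.
\end{proposition}
\begin{proof}
Put $T=\psi(\Link(w))$ and $S=T^\perp=\psi(\overline w)\neq\varnothing$. By Lemma \ref{lem:splitting}, $T$ is not splitting. So it suffices to show that $T$ is the link of a vertex.

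Suppose that it is not. Then $T\subsetneq\Link(a)$ for all $a\in S$. As $T$ is not splitting, $S$ lies in a single connected component $A$ of $\Gamma\setminus T$. By the definition of $\psi$,
\begin{equation}\label{eq:notedge}
M_b\not\prec N_{\Link(w)}\quad\text{for all }b\in A.
\end{equation}

Put $X=\Lambda\setminus\{w\}$ and fix $a\in S$. Since $\overline a\subsetneq S$, the closed set $\phi(\overline a)$ is strictly contained in $\overline w$. Hence it does not contain $w$. As $a\in\psi(\phi(\overline a))$, we get $M_a\prec N_X$. By \eqref{eq:notedge} and Proposition \ref{prop:embed}(2), after conjugating $M$ by a unitary we may assume that $M_a\subseteq\calN_X$.

If $b\in A$ and $M_b\subseteq\calN_X$, then \eqref{eq:notedge} and Lemma \ref{lem:mixing}(2) give $M_{\Link(b)}\subseteq\calN_X$. As $A$ is connected, $M_S\subseteq M_A\subseteq\calN_X$. But $w\in\phi(S)$, so $N_w\prec M_S\prec N_X$. This contradicts $w\notin X$.
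\end{proof}

\begin{theorem}\label{thm:main}
Theorem \ref{thmA} holds. In addition, $M_{\overline v}\prec N_{\overline{\alpha(v)}}\prec M_{\overline v}$ for all $v\in\Gamma_\red$. In cases {\rm(a)} and {\rm(b)}, $M_S$ is stably isomorphic to $N_{\phi(S)}$ for every non-empty closed $S$, in particular for every irreducible component $S$ of $\Gamma$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:lattice} and Lemma \ref{lem:splitting}, $\phi$ is a bijection between the splitting sets of the two graphs. By Proposition \ref{prop:links} and its mirror version, it is also a bijection between the links of non-redundant vertices. Since $\phi$ preserves the relation $T_1^\perp\subseteq T_2$, it gives an isomorphism $\widehat\Gamma\to\widehat\Lambda$. It also gives an isomorphism $\alpha:\Gamma_\red\to\Lambda_\red$ with $\phi(\Link(v))=\Link(\alpha(v))$.

Let $v\in\Gamma_\red$ and $w=\alpha(v)$. Then $\phi(\overline v)=\overline w$, so $M_v\prec N_{\overline w}$ and $N_w\prec M_{\overline v}$. Applying (I1) twice gives $M_{\overline v}\prec N_{\overline w}\prec M_{\overline v}$. Proposition \ref{prop:embed}(4) provides the stable isomorphism and, if $M=N$, the unitary $u_v$. The same proposition gives the claim about closed sets in cases (a) and (b).

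Finally, let $M=N$ and suppose that $v$ is not isolated. Then $w$ is not isolated either. After conjugating by $u_v$ we have $M_{\overline v\cup\Link(v)}=N_{\overline w\cup\Link(w)}$. Hence $M_v\subseteq N_{\Lambda_w}$ and $N_w\subseteq M_{\Gamma_v}$. For $z\notin\Lambda_w$ we have $\Lambda_w\cap\Link(z)=\varnothing$. So by Lemma \ref{lem:mixing}(2), $M_b\subseteq N_{\Lambda_w}$ implies $M_{\Link(b)}\subseteq N_{\Lambda_w}$. Following paths gives $M_{\Gamma_v}\subseteq N_{\Lambda_w}$. The reverse inclusion holds by symmetry.
\end{proof}

\section{Absorption of redundant vertices}\label{sec:abs}

We need two inputs from free probability. The first is due to Dykema \cite{Dy93,Dy94}; see also \cite{Ra}. With the uniform trace on $\CC^3$, we have $\CC^3*\CC^3\simeq\calL(\FF_{4/3})$ and $R*R\simeq\calL(\FF_2)$. Moreover, the free product of an interpolated free group factor with $\calL(\ZZ)$, with $R$, or with another such factor is again an interpolated free group factor.

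\begin{theorem}[\cite{OAI}; see also \cite{Sh}]\label{thm:fgf}
The interpolated free group factors $\calL(\FF_r)$, $1<r\leq\infty$, are all isomorphic.
\end{theorem}

The first step of the next proof produces an isomorphism that fixes one free factor and conjugates another. A closely related statement for two Haar unitaries is proved in \cite{Sh}. By using finite-dimensional subalgebras we need only the statement of Theorem \ref{thm:fgf}.

\begin{proof}[Proof of Theorem \ref{thmD}]
Choose unital copies $A\subseteq M_x$ and $B\subseteq M_y$ of $\CC^3$ with the uniform trace. The vertices $x,y,v$ are pairwise non-adjacent, so $A$, $B$ and $M_v$ generate $L=A*B*M_v$. By Theorem \ref{thm:fgf} there is an isomorphism $\pi:A*B\to L$. Any two trace-preserving unital embeddings of $\CC^3$ into a II$_1$-factor are unitarily conjugate. So we may assume that $\pi|_A=\mathrm{id}$, and then $\pi|_B=\Ad u$ for a unitary $u\in L$. Thus
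\begin{equation}\label{eq:absorb}
L=A*uBu^*.
\end{equation}

Put $T=\Link(v)$ and $D=M_T$. Since $x$ and $y$ dominate $v$, the algebra $D$ commutes with $L$. Let $\Gamma_1$ be the union of $T$ and the component of $x$ in $\Gamma\setminus\Star(v)$. Let $\Gamma_2$ be the union of $T$ and the other components. With $P_i=M_{\Gamma_i}$ we have
\[
M_{\Gamma\setminus\{v\}}=P_1*_DP_2,\qquad M_\Gamma=P_1*_D(D\ovt M_v)*_DP_2.
\]

Let $K$ be the algebra generated by $P_1$ and $L$. Associativity of amalgamated free products gives
\[
K=P_1*_{D\otimes A}(D\ovt L),\qquad M_\Gamma=K*_{D\otimes B}P_2.
\]
By \eqref{eq:absorb}, the first identity becomes $K=P_1*_D(D\otimes uBu^*)$. Conjugating the second identity by $u\in K$ yields
\[
M_\Gamma=K*_{D\otimes uBu^*}uP_2u^*=P_1*_DuP_2u^*.
\]
As $u$ commutes with $D$, the identity on $P_1$ and $\Ad u$ on $P_2$ combine to the required isomorphism.
\end{proof}

To absorb infinitely many vertices we use a limit argument. It is the one given for the automorphism approximation property in \cite[Section 1]{Sh}.

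\begin{proposition}\label{prop:completion}
For every non-empty countable graph $\Gamma$ we have $L_\Gamma\simeq L_{\widehat\Gamma}$.
\end{proposition}
\begin{proof}
Classes of twins are modules without edges. Collapsing them and using Theorem \ref{thm:fgf} gives $L_\Gamma\simeq L_{\Gamma^0}$. Enumerate $\widehat\Gamma\setminus\Gamma^0$, and let $K_n$ be the graph product over $\Gamma^0$ together with the first $n$ of these vertices. By Lemma \ref{lem:completion}, Theorem \ref{thmD} applies to each inclusion $K_n\subseteq K_{n+1}$. This finishes the proof if the enumeration is finite, so assume that it is infinite.

We claim that each inclusion $K_n\subseteq K_{n+1}$ is a pointwise $\|\cdot\|_2$-limit of isomorphisms. Let $D\subseteq K_n$ be the graph product over the link of the new vertex, and write $K_n[E]=K_n*_D(D\ovt E)$. Then $K_{n+1}=K_n[\calL(\FF_2)]$. Theorem \ref{thmD} gives an isomorphism $K_n\to K_n[\calL(\FF_\infty)]$ that fixes $D$. It therefore extends to an isomorphism from the inclusion $K_n\subseteq K_{n+1}$ onto the inclusion
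\[
K_n[\calL(\FF_\infty)]\subseteq K_n[\calL(\FF_\infty*\FF_2)].
\]
For each $k$ there is a group isomorphism $\FF_\infty\to\FF_\infty*\FF_2$ fixing the first $k$ generators. These prove the claim.

Choose $\|\cdot\|_2$-dense sequences $(x_i)_{i\geq0}$ in $K_0$ and $(y_i)_{i\geq0}$ in $L_{\widehat\Gamma}$, with $y_i\in K_i$. Put $\Theta_0=\mathrm{id}$ and define isomorphisms $\Theta_{n+1}=\theta_n\circ\Theta_n:K_0\to K_{n+1}$ inductively. Here $\theta_n:K_n\to K_{n+1}$ is an isomorphism that moves each of the elements
\[
\Theta_n(x_i),\qquad\Theta_n(\Theta_j^{-1}(y_i)),\qquad i\leq j\leq n,
\]
by at most $2^{-n}$. The maps $\Theta_n$ converge pointwise to a trace-preserving $*$-homomorphism $\Theta:K_0\to L_{\widehat\Gamma}$. It satisfies $\|\Theta(\Theta_j^{-1}(y_i))-y_i\|_2\leq2^{1-j}$ for $j\geq i$, so it is onto.
\end{proof}

\begin{corollary}\label{cor:dominated}
Let $M_\Gamma$ be a graph product of II$_1$-factors and let $v$ be a dominated vertex. Replacing $M_v$ by $M_v*R$ or by $M_v*\calL(\FF_2)$ does not change $M_\Gamma$ up to isomorphism. Consequently, over every non-rigid graph there are two families of factors in $\Cvert$ that have isomorphic graph products but cannot be matched up to stable isomorphism.
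\end{corollary}
\begin{proof}
Let $x$ dominate $v$. The replacement amounts to adding a twin $v'$ of $v$ that carries $R$ or $\calL(\FF_2)$. Both $v$ and $x$ dominate $v'$, and $v$ is isolated in the complement of $\Star(v')$. So Theorem \ref{thmD} removes $v'$ again.

For the last claim put $\calL(G)$ at every vertex, where $G$ is an icc hyperbolic group with property (T). The factor $\calL(G*\FF_2)$ lies in $\Cvert$ and does not have property (T).
\end{proof}

\begin{corollary}\label{cor:raag}
Let $\Gamma$ be the path with five vertices, and let $\Lambda$ be $\Gamma$ with a leaf attached to its middle vertex. Both graphs are prime. Their right-angled Artin groups have isomorphic group von Neumann algebras. Also $L_\Gamma\simeq L_\Lambda$ and $R_\Gamma\simeq R_\Lambda$.
\end{corollary}
\begin{proof}
A tree with at least four vertices is prime if no two leaves share a neighbour. The new leaf is dominated by the second and fourth vertices of the path, and its star separates them. Apply Theorem \ref{thmD} with all vertex algebras equal to $\calL(\ZZ)$, to $\calL(\FF_2)$, or to $R$.
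\end{proof}

\section{Classification of graph products}\label{sec:class}

\subsection{Free group factors}\label{sub:free}

\begin{proof}[Proof of Theorem \ref{thmB}]
Proposition \ref{prop:completion} gives (1)$\Rightarrow$(2). The implication (2)$\Rightarrow$(3) is trivial, and (3)$\Rightarrow$(1) is case (c) of Theorem \ref{thmA}.

Now let the graphs be finite. Then (2)$\Rightarrow$(5) is trivial, and (5)$\Rightarrow$(4) is case (a) of Theorem \ref{thmA}. If the components are prime, case (b) gives the same implication for arbitrary II$_1$-factors.

For (4)$\Rightarrow$(2) it suffices to show that $L_\Gamma\simeq L_{\Gamma_\red}$. Deleting one of two twins does not change $L_\Gamma$, by Theorem \ref{thm:fgf}. Neither does deleting a redundant vertex, by Theorem \ref{thmD}. After finitely many deletions we reach a graph $\Gamma'$ with $\Gamma'=\Gamma'_\red$ and $L_{\Gamma'}\simeq L_\Gamma$. By Theorem \ref{thmA}, $\Gamma'\simeq\Gamma_\red$.
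\end{proof}

\subsection{The hyperfinite II$_1$-factor}\label{sub:hyp}

\begin{proof}[Proof of Theorem \ref{thmC}]
No move changes the graph product up to isomorphism. For (M1) this holds because $R\ovt R\simeq R$. For (M2) it holds because the free product of any two labels is isomorphic to $\calL(\FF_2)$. For (M3) it is Theorem \ref{thmD}. For (M4) it is Corollary \ref{cor:dominated} together with $R*R\simeq\calL(\FF_2)$. The process stops, since each move deletes a vertex or removes a label $R$.

It remains to show that two labelled graphs which admit no move are isomorphic whenever their graph products are stably isomorphic. Such graphs equal their reduced graphs and satisfy assumption (a). So Theorem \ref{thmA} gives a graph isomorphism $\alpha$. If $v$ is dominated, then so is $\alpha(v)$, and both are labelled $\calL(\FF_2)$. Otherwise $\overline v=\{v\}$ and $\overline{\alpha(v)}=\{\alpha(v)\}$. Then the two labels are stably isomorphic, hence equal.
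\end{proof}

For trees the invariant takes a simple form. The ``only if'' part of the next corollary is due to Caspers and Chen \cite{CC}.

\begin{corollary}
For a finite tree $\Gamma$ let $I(\Gamma)$ be the subtree of vertices of degree at least $2$. For finite trees $\Gamma$ and $\Lambda$ we have $R_\Gamma\simeq R_\Lambda$ if and only if $I(\Gamma)\simeq I(\Lambda)$.
\end{corollary}
\begin{proof}
If $I(\Gamma)$ is empty, then $\Gamma^R$ is one vertex labelled $R$. If $|I(\Gamma)|=1$, then $\Gamma^R$ is an edge with labels $R$ and $\calL(\FF_2)$. Suppose that $|I(\Gamma)|\geq2$. No vertex of $I(\Gamma)$ is dominated and every leaf is. A leaf is redundant exactly when its neighbour has at least two neighbours in $I(\Gamma)$. So $\Gamma^R$ is $I(\Gamma)$, labelled by $R$, with one vertex labelled $\calL(\FF_2)$ attached to each of its leaves. Thus $\Gamma^R$ and $I(\Gamma)$ determine each other.
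\end{proof}

\end{document}
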